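# The critical-window profile for lattice trees, lattice animals and self-avoiding walk on high-dimensional tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** Liu and Slade computed the critical scaling profile of trees and connected subgraphs on the complete graph. They conjectured that the same profile governs lattice trees and lattice animals on the torus in dimensions $d>8$. We prove this for sufficiently spread-out models in every $d>8$, throughout the critical window, for the susceptibility and for the plateau of the two-point function. We also prove the corresponding conjecture for nearest-neighbour self-avoiding walk in every $d\ge5$. Along the way we show that the square condition alone implies that the number of $n$-edge lattice animals is asymptotic to $Cn^{-5/2}z_c^{-n}$, and that uniform lattice trees and animals have local limits.

## 1. Introduction

### 1.1 Models

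Give $\mathbb Z^d$ the edges $\{x,x+e\}$ with $e\in\mathcal N$. The set of *steps* $\mathcal N$ is either $\{\|e\|_1=1\}$ (nearest-neighbour, $L=1$) or $\{0<\|e\|_\infty\le L\}$ (spread-out). An *animal* is a finite connected subgraph, and a *tree* is an acyclic animal. We call these two models *branched*. Put
$$p=1\ \text{ for self-avoiding walk},\qquad p=2\ \text{ for the branched models},\qquad \gamma=1/p .$$

A *chain* is a triple $\omega=(A,x,y)$, taken modulo translation. Here $A$ is a tree or animal containing $x$ and $y$, or a self-avoiding path from $x$ to $y$, according to the model. By default we place $x$ at $0$. The chain has $|\omega|$ edges, $\|\omega\|$ vertices and displacement $X(\omega)=y-x$. The two-point function and susceptibility are
$$G_z(x)=\sum_{\omega:X(\omega)=x}z^{|\omega|},\qquad \chi(z)=\sum_xG_z(x).$$
Let $z_c$ be the radius of convergence of $\chi$, and write $G=G_{z_c}$. It is classical that $\chi(z)\uparrow\infty$ as $z\uparrow z_c$ (see [8, 10]).

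Let $\mathbb T=(\mathbb Z/r\mathbb Z)^d$ with $r>2L$, and let $V=r^d$. We identify $\mathbb T$ with $\Lambda=[-r/2,r/2)^d\cap\mathbb Z^d$. The torus quantities are denoted $G_z^{\mathbb T}$ and $\chi^{\mathbb T}$.

Write $\langle x\rangle=\max(|x|,1)$. We use two hypotheses.

**(S)** $G^{*p}\in\ell^2(\mathbb Z^d)$. This is the bubble condition for walks and the square condition for branched models.

**(NC)** $d>4p$, and $G_z(x)\le C\langle x\rangle^{2-d}e^{-c|x|/\sqrt{\chi(z)}}$ for all $x$ and all $z<z_c$ close to $z_c$.

Condition (NC) implies (S). It is a theorem in the following cases:

- nearest-neighbour self-avoiding walk in $d\ge5$, by Liu [8] and the asymptotics of the mass and susceptibility in [6];
- trees and animals in $d>8$ with $L\ge L_0(d)$, by Liu and Slade [10, Theorems 1.1 and 1.2] and the bound $\chi\asymp(z_c-z)^{-1/2}$ of [5].

Condition (S) also holds for nearest-neighbour trees and animals in $d>18$, by the infrared bound of Fitzner and van der Hofstad [4].

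### 1.2 Previous results

Let $I_k(s)=\int_0^\infty x^ke^{-x^4/4-sx^2/2}\,dx$. On the complete graph, the critical profile is $I_1$ for self-avoiding walk (Slade [14]) and $I_0$ for trees and connected subgraphs (Liu and Slade [9]). The same profiles were conjectured on the torus, for walks by Michta, Park and Slade [12] and for trees and animals in [9, 10]. Numerical evidence for walks is in [3].

For these models, the rigorous torus results were order-of-magnitude bounds. The upper and lower bounds match only when $z\le z_c-C V^{-1/2}$ with $C$ large [8, 10]. Michta and Slade [13] showed that weakly self-avoiding walks of length $o(\sqrt V)$ do not feel the torus. For percolation, Blanc-Renaudie and Nachmias [1] obtained the Erdős–Rényi scaling limit on the torus.

On $\mathbb Z^d$, Hara and Slade [7] proved the $n^{-5/2}$ law for high-dimensional lattice trees. For animals, only $\chi\asymp(z_c-z)^{-1/2}$ was known [5]; see the discussion in [10]. Markering [11] constructed the two-sided infinite self-avoiding walk in $d\ge5$, and notes that the existence of the local limit of lattice trees is open.

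### 1.3 New results

**Theorem 1 (torus profile).** *Assume (NC). There are constants $\mathsf A,g\in(0,\infty)$ with the following property. Fix $s\in\mathbb R$, let $z=z_ce^{s/\sqrt V}$, and put*
$$\Phi(s)=\frac{\mathsf A}{\Gamma(\gamma)}\int_0^\infty y^{\gamma-1}e^{sy-gy^2/2}\,dy=\frac{2\mathsf A}{\Gamma(\gamma)(2g)^{\gamma/2}}\;I_{2\gamma-1}\big(-s\sqrt{2/g}\,\big).$$

*(a) As $r\to\infty$,*
$$\chi^{\mathbb T}(z)\sim V^{\gamma/2}\,\Phi(s).$$
*For a torus chain chosen with probability proportional to $z^{|\omega|}$, the variable $|\omega|/\sqrt V$ converges in law, with limiting density proportional to $y^{\gamma-1}e^{sy-gy^2/2}$.*

*(b) If $x=x_r\in\Lambda$ satisfies $|x|^{d-4}/V^{1-\gamma}\to\infty$, then*
$$G^{\mathbb T}_z(x)-G(x)\sim V^{\gamma/2-1}\,\Phi(s).$$

For trees and animals this gives $V^{1/4}I_0$ and $V^{-3/4}I_0$. For walks it gives $V^{1/2}I_1$ and $V^{-1/2}I_1$. By monotonicity, the parametrisation $z=z_c(1+s/\sqrt V)$ gives the same limits.

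The condition in (b) is $|x|\to\infty$ for walks and $|x|\gg r^{d/(2d-8)}$ for branched models. It excludes a vanishing fraction of the torus. The conjecture in [10] is stated for all $x$, but some restriction is necessary. Indeed, for branched models $z\partial_zG^{\mathbb T}_z(0)\ge(\chi^{\mathbb T}-1)/2$, so by (a) the value $G_z^{\mathbb T}(0)$ changes by at least order $V^{-1/4}$ across the window.

**Theorem 2 (enumeration and local limit).** *For trees or animals, assume only (S).*

*(a) There is $\mathsf A\in(0,\infty)$ such that $\chi(z_ce^{-\delta})\sim\mathsf A\delta^{-1/2}$ as $\delta\downarrow0$.*

*(b) The uniform $n$-edge tree or animal containing $0$ converges locally in law to an infinite rooted one, denoted $\mathcal P$.*

*(c) Let $2\rho$ be the mean degree of the root of $\mathcal P$. The number of $n$-edge trees or animals modulo translation satisfies*
$$a_n\sim\pi^{-1/2}\rho^2\mathsf A\;n^{-5/2}z_c^{-n}.$$

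The constants in Theorem 1 are identified. In all three models $\mathsf A=\lim_{\delta\downarrow0}\delta^\gamma\chi(z_ce^{-\delta})$, and
$$g=\frac{\beta}{\rho^2},\qquad \beta=\mathbb E\,\frac1{\#(\mathcal P\cap\mathcal P')} .$$
Here $\mathcal P'$ is an independent copy of $\mathcal P$, and $\#$ counts vertices. For walks, $\mathcal P$ is the two-sided infinite self-avoiding walk and $\rho=1$.

We do not treat the critical dimensions $d=4p$. For nearest-neighbour branched models, Theorem 1 remains conditional on (NC).

### 1.4 Method

An ergodic argument shows that the neighbourhood of an endpoint of a long chain decouples from all global observables (Section 3). This gives Theorem 2, and it lets us close a chain into a loop around the torus (Section 6). From there we obtain a differential equation for the probability that a chain projects injectively to the torus (Section 7). No lace expansion is used beyond the cited verification of (S) and (NC).

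The ergodic argument combines Hopf's past–future argument with the principle that bounded interaction across a cut forces uniqueness of one-dimensional Gibbs states [2]. For walks, identity (3.1) and ergodicity were proved by other means in [11], which also suggests studying trees through their pivotal edges. The interpolation in Section 7 is in the spirit of the Chen–Stein method. The lifting of animals follows [10].

## 2. Chains of beads

In Sections 2–4 we assume (S).

We use the standard *path inequality* [5]. The total weight $\sum z^{|A|}$ of trees or animals containing edge-disjoint paths from $x_i$ to $y_i$, $1\le i\le m$, is at most $\prod_iG_z(y_i-x_i)$. To see this, grow the paths edge by edge into edge-disjoint connected subgraphs with union $A$. The inequality holds coefficientwise, and also on the torus.

An edge of a chain is *pivotal* if its removal separates the two endpoints. A *bead* is a chain with no pivotal edge; for walks it is a single vertex. Every chain is uniquely a word
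$$\omega=b_0e_1b_1\cdots e_\ell b_\ell$$
of beads and steps, where $\ell=\ell(\omega)$ is the number of pivotal edges. A word, laid end to end in $\mathbb Z^d$, is a chain exactly when its beads are vertex-disjoint. We use this rule to define infinite and bi-infinite chains.

We write $\omega^*$ for the reversed chain, $[\omega]_j$ for the initial word with $j$ beads, and $\omega^{\ge j}$ for the vertices in the beads $b_i$ with $i\ge j$. The shift $\sigma$ deletes $b_0e_1$. A *local function* is a bounded function of $[\omega]_j$ for some $j$.

For $q=(z,\zeta)$ with $z<z_c$ and $0<\zeta\le1$, put $w_q(\omega)=z^{|\omega|}\zeta^{\ell(\omega)}$. Define $G_q$ and $\chi_q$ using these weights, and let $P_q=w_q/\chi_q$, with expectation $E_q$. This law is invariant under reversal. We abbreviate $(z,1)$ to $z$ and put $q_c=(z_c,1)$. By Fatou's lemma, $\chi_q\to\infty$ as $q\to q_c$.

Let $H^j_q(v)$ be the $w_q$-weight of chains with $\ell\ge j$ whose last bead contains $v$. We omit $j$ when $j=0$, and omit $q$ when $q=q_c$.

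**Lemma 3.** *The total weight $\sum_bz_c^{|b|}$ of beads is finite. There are $C_0<\infty$ and $K\in\ell^1(\mathbb Z^d)$ such that*
$$P_q(v\in\omega^{\ge j})\le C_0H_q^j(v),\qquad H_q\le K*G_q*G_z^{*(p-1)},\tag{2.1}$$
$$\sum_{\omega:X(\omega)=x}\|\omega\|\,w_q(\omega)\le\chi(z)^{p-1}(K*G_q*G_q)(x).\tag{2.2}$$

*Proof.* Cut after the bead containing $v$. The remainder has weight at most $1+|\mathcal N|z_c\chi_q\le C_0\chi_q$, which gives the first bound. For walks the rest is immediate, with $K=\delta_0$.

In a branched model, a bead from $0$ to $y$ contains two edge-disjoint paths from $0$ to $y$. So the total bead weight is at most $\|G\|_2^2$. Any vertex $v$ of the bead is joined to a point $u$ on one of these paths by a further edge-disjoint path. Hence such beads containing $v$ have weight at most
$$\sum_uG(y)G(u)G(y-u)G_z(v-u).$$
Put $T=G\cdot(G*G)$, which is in $\ell^1$ by Cauchy–Schwarz. Summing the last bound over $y$ gives $(T*G_z)(v)$, and summing it over $v$ gives $\chi(z)T(y)$.

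The possibly empty part of a chain on either side of a given bead contributes at most $D*G_q$, where $D=\delta_0+z_c\mathbf 1_{\mathcal N}$. So we may take $K=D*D*T$. ∎

Thus $H\in\ell^2$, and $\varepsilon_j:=\|H^j\|_2\to0$ by dominated convergence. For independent chains with laws $P_q$ and $P_{q'}$, a union bound gives, uniformly in $q,q',v$,
$$\Pr\big(\omega^{\ge j}\cap(v+\omega')\ne\emptyset\big)\le C\varepsilon_j,\qquad \Pr\big(\omega\cap(v+\omega')\neq\emptyset\big)\le C(H*H)(v).\tag{2.3}$$
The last quantity tends to $0$ as $|v|\to\infty$.

The $P_q$-probability of beginning with $b_0e_1\cdots b_{j-1}e_j$ is at most $\prod_iz_c^{|b_i|+1}$, which is summable. Also $P_q(\ell<j)\le C_j/\chi_q$. So the laws of $[\omega]_j$ are tight as $q\to q_c$, and every subsequential limit is carried by infinite chains.

By tightness, (2.1) and (2.3), the indicator that independent chains with given starting points avoid each other, or avoid a fixed finite set, is uniformly approximable in $L^1$ by finite sums of products of local functions. We call this property *locality*.

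## 3. Uniqueness and decoupling

Let $\mathcal G$ be the convex set of probability measures $\mu$ on infinite chains that satisfy $\mu(v\in\omega^{\ge j})\le C_0H^j(v)$ for all $v,j$, and
$$\int F(\omega)\mathbf 1\{\omega\text{ begins with }be\}\,d\mu=z_c^{|b|+1}\int F(be\omega)\mathbf 1\{be\omega\text{ is a chain}\}\,d\mu\tag{3.1}$$
for all $b$, $e$ and bounded $F$. The measure $P_q$ satisfies (3.1) with the factor $z^{|b|+1}\zeta$. By locality, its subsequential limits as $q\to q_c$ lie in $\mathcal G$. The bounds (2.3) hold for members of $\mathcal G$ as well.

Fix $\mu\in\mathcal G$. We record three facts.

**Modifications.** A *modification* of an infinite chain deletes finitely many initial beads and prepends finitely many, so that the result is a chain. There are countably many such operations. By (3.1), each pulls $\mu$-null sets back to $\mu$-null sets.

**Joining.** Suppose that infinite chains $\omega'$ and $v+\omega$ are disjoint. Connect them by a shortest lattice path. For walks, also discard the two initial segments preceding the ends of that path. For every large $j$, the result is a bi-infinite chain
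$$(\sigma^j\omega')^*\,(-e_j')\,\eta\,e_j\,\sigma^j\omega\tag{3.2}$$
with $\eta$ finite and both tails in their original positions. By (2.3), a suitable $v$ exists for $\mu\otimes\mu$-almost every pair.

**The two-sided measure.** Define a finite measure $\nu$ on bi-infinite chains $\omega'^*e_0\omega$ with a marked step $e_0$ as follows. Take $\mu\otimes\mu$ times counting measure on $\mathcal N$, and restrict to words that are chains. Joining and modification show that $\nu\ne0$.

The measure $\nu$ is invariant under the shift $S$ of the marked step. Indeed, apply (3.1) to the first bead of $\omega$, or to the first bead of $\omega'$. Both give the measure
$$z_c^{|b|+1}\mathbf 1\{\omega'^*ebe'\omega\text{ is a chain}\}\,\mu(d\omega')\mu(d\omega),$$
with $e$ marked in the first case and $e'$ marked in the second.

A *character* is a function $\psi=e^{i(k\cdot X+\tau|\cdot|)}$ on finite words, with $k\in(-\pi,\pi]^d$ and $\tau\in(-\pi,\pi]$. For walks we only allow $\tau=0$.

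**Proposition 4.** *Suppose that $h\in L^\infty(\mu)$ is nonzero and that $h=\psi(b_0e_1)\,h\circ\sigma$ almost surely. Then $\psi\equiv1$ and $h$ is constant.*

*Proof.* Regard $h$ as a function of the future half $\omega$ under $\nu$. Then $h=\psi_n\cdot h\circ S^{-n}$, where $|\psi_n|=1$ and $\psi_n$ depends only on the past $(\omega',e_0)$.

Approximate $h$ in $L^1(\nu)$ by a local function $f$. For large $n$, the function $\psi_n\cdot f\circ S^{-n}$ depends only on the past, and by invariance it approximates $h$ equally well. Hence there is a function $\tilde h$ such that $h(\omega)=\tilde h(\omega',e_0)$, $\nu$-almost everywhere.

For $\mu\otimes\mu$-almost every pair, these identities hold simultaneously for all modifications. So every chain of the form (3.2) satisfies
$$\tilde h(\sigma^j\omega',-e_j')=\psi(\eta e_j)\,h(\sigma^j\omega).\tag{3.3}$$
Taking moduli gives $|h(\omega)|=\lim_j|\tilde h(\sigma^j\omega',-e'_j)|$. The two sides are independent under $\mu\otimes\mu$. Therefore $|h|$ is a nonzero constant.

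By (2.1), the chain (3.2) almost surely omits some vertex of $\mathbb Z^d$. In a branched model we may therefore add a pendant edge to it. For large $j$ this increases $|\eta|$ by one and leaves $X(\eta)$ unchanged. By (3.3), $\tau=0$.

Let $u$ be a coordinate vector. For distant $v$, both $v+\omega$ and $v+u+\omega$ avoid $\omega'$ with positive probability. The two connectors $\eta$ have displacements differing by $u$, so $e^{ik\cdot u}=1$. Thus $\psi\equiv1$. The independence argument now applies to $h$ itself. ∎

If $\mu_1,\mu_2\in\mathcal G$ and $\mu=(\mu_1+\mu_2)/2$, then (3.1) shows that $h=d\mu_1/d\mu$ satisfies $h=h\circ\sigma$. Hence $\mu_1=\mu_2$. So $\mathcal G=\{\mu\}$, and $P_q\to\mu$ locally as $q\to q_c$.

**Proposition 5 (decoupling).** *Let $q_m\to q_c$, let $|F_m|\le1$, and let $\psi$ be a character. Suppose that for every $b,e$,*
$$E_{q_m}\big[\,|F_m(be\omega)-\psi(be)F_m(\omega)|\,;\ be\omega\text{ is a chain}\big]\to0 .$$
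*Then $E_{q_m}[fF_m]-\mu(f)E_{q_m}[F_m]\to0$ for every local $f$. If $\psi\not\equiv1$, then $E_{q_m}[F_m]\to0$.*

*Proof.* By tightness, every subsequence has a further subsequence along which the complex measures $F_mP_{q_m}$ converge locally. The limit is $h\mu$ for some $|h|\le1$.

Apply the $P_q$ version of (3.1) to $fF_m$, and pass to the limit using locality. Comparison with (3.1) gives $h=\psi(b_0e_1)\,h\circ\sigma$. By Proposition 4, $h$ is constant, and $h=0$ if $\psi\not\equiv1$. ∎

Let $f,f'$ be local. Apply Proposition 5 to $F_m=f'(\omega^*)\psi_m(\omega)$, along a subsequence where the characters $\psi_m$ converge. Then reverse the chain and apply it again. As $q\to q_c$ we obtain
$$E_q[f(\omega)f'(\omega^*)\psi(\omega)]=\mu(f)\mu(f')E_q[\psi]+o(1),\quad\text{uniformly in }\psi.\tag{3.4}$$

**The geometric cut.** Let $q=(z,\zeta)$ and $q'=(z,\zeta')$ with $\zeta'<\zeta$. Take $\omega\sim P_q$ and an independent $J$ with $\Pr(J\ge i)=(\zeta'/\zeta)^i$. If $J<\ell(\omega)$, write $\omega=\omega_1e\omega_2$ with $\ell(\omega_1)=J$. Otherwise the cut *fails*, which has probability $\chi_{q'}/\chi_q$. The outcome $(\omega_1,e,\omega_2)$ has probability
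$$(\zeta-\zeta')z\chi_{q'}\,P_{q'}(\omega_1)P_q(\omega_2)\,\mathbf 1\{\omega_1e\omega_2\text{ is a chain}\}.\tag{3.5}$$
Let $\alpha>0$ be $z_c$ times the total mass of $\nu$. Summing (3.5) and using locality gives
$$\chi_{q'}^{-1}-\chi_q^{-1}\sim\alpha(\zeta-\zeta')\qquad(q,q'\to q_c).\tag{3.6}$$

## 4. Proof of Theorem 2

### 4.1 The susceptibility

We show that, in all three models,
$$\chi(z_ce^{-\delta})\sim\mathsf A\delta^{-\gamma}.\tag{4.1}$$
For walks, $\chi_{(z,\zeta)}=\chi(z\zeta)$, so (3.6) gives (4.1) with $\mathsf A=1/\alpha$.

For a branched model, a *hub* is a tree or animal with three marked vertices $y_1,y_2,y_3$ in one 2-edge-connected component, modulo translation.

Hubs have finite total weight at $z_c$. Indeed, a hub contains a closed trail through $y_1$ and $y_2$. It also contains two further edge-disjoint paths from $y_3$ to points $v,v'$ of this trail. Cut the trail at $y_1,y_2,v,v'$. The path inequality bounds the total weight by $C\|G*G\|_\infty G^{*4}(0)<\infty$.

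Now consider a triply rooted tree or animal $(A,x_1,x_2,x_3)$. Its 2-edge-connected components form a tree, in which the three roots have a median. For each root outside the median component, remove the first bridge on the way from the median to that root. This is a bijection onto configurations consisting of a hub and up to three *arms*. The arm $\omega_i$ is a chain attached at $y_i$ by a step $e_i$, and the hub and arms are pairwise disjoint. Define
$$\kappa=\sum_{\text{hubs }B}\ \sum_{e_1,e_2,e_3}z_c^{|B|+3}\,\mu^{\otimes3}(\text{the hub and arms are pairwise disjoint})<\infty .$$

We have $\kappa>0$. By (2.3), three independent infinite chains placed far apart are disjoint with positive probability. Join the closest two by a shortest path, and then join the third to their union. The result is a hub with three arms that are modifications of the original chains. If $\kappa$ were zero, this would be a null event.

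Put $\rho=\mu(\deg0)/2$. Since $|A|=\sum_{x_3}\deg(x_3)/2$, we can write $z\chi'(z)$ as a sum over hubs and arms. Terms with an absent arm total $O(\chi^2)$. For the other terms, locality, (3.4) and dominated convergence give $z\chi'\sim\kappa\rho\chi^3$. Integration proves (4.1), with $\mathsf A=(2\kappa\rho)^{-1/2}$.

By (4.1) and Laplace transforms, $\delta|\omega|$ converges under $P_{z_ce^{-\delta}}$ to the Gamma law of shape $\gamma$. In the branched models we also have
$$|\omega|/\|\omega\|\to\rho\quad\text{in }P_z\text{-probability as }z\uparrow z_c .\tag{4.2}$$
Indeed, given $A$, the two endpoints are independent uniform vertices. So (3.4) shows that the first two moments of the average degree converge to $2\rho$ and $(2\rho)^2$.

### 4.2 Oscillating characters

**Lemma 6.** *Along sequences with $q\to q_c$, we have $E_q[\psi]\to0$ in each of these cases:*

*(a) the model is branched, $q=z_ce^{-\delta}$, $k=0$ and $|\tau|/\delta\to\infty$;*

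*(b) (NC) holds, $\tau=0$ and $|k|^2\chi_q\to\infty$.*

*Proof.* By Proposition 5 and compactness we may assume $(k,\tau)\to0$. Suppose that $|E_q\psi|$ stays bounded away from $0$.

Define $z'=z_ce^{-|\tau|}$ in case (a), and define $z'$ by $\chi(z')=|k|^{-2}$ in case (b). Then $z'\to z_c$ and $\chi(z')/\chi_q\to0$.

Every limit law of $\psi$ under $P_{z'}$ is atomless. In case (a) this follows from the Gamma limit. In case (b), (NC) shows that $|k|X$ is tight with absolutely continuous limits.

Put $\zeta'=1-1/\chi(z')$, $q'=(z,\zeta')$ and $q''=(z',\zeta')$. By (3.6) we have $1-\zeta=o(1-\zeta')$ and $\chi_{q'}\asymp\chi_{q''}\asymp\chi(z')$. In particular the cut (3.5) succeeds with probability tending to one. Locality, (3.4) and (3.6) then give
$$E_q\psi=E_{q'}\psi\cdot E_q\psi+o(1).$$
Hence $\psi\to1$ in $P_{q'}$-probability. Since $P_{q''}\le CP_{q'}$, the same is true under $P_{q''}$. But $P_{q''}\le CP_{z'}$, which contradicts atomlessness. ∎

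### 4.3 Fixed size

Let $c_n=z_c^n\,\#\{\omega:|\omega|=n\}$ in a branched model. We first prove
$$c_n\le C(n+1)^{-1/2}.\tag{4.3}$$
By (4.1), $\sum_{m\le n}c_m\le C\sqrt{n+1}$. By the path inequality, $nc_n\le C(c*c*c)_n$.

Let $M_n=\max_{m\le n}\sqrt{m+1}\,c_m$. Fix $\epsilon<1/4$, and put $c'=c\mathbf 1_{[\epsilon n,n]}$ and $\tilde c_m=c_me^{-m/n}$. For large $n$, the terms of $(c*c*c)_n$ with two indices below $\epsilon n$ total at most $C\epsilon M_n\sqrt n$. The other terms total at most
$$C(c'*c'*\tilde c)_n\le C\int_{-\pi}^{\pi}|\widehat{c'}|^2\,|\widehat{\tilde c}|\,d\tau .$$

We have $\|c'\|_2^2\le CM_n\epsilon^{-1/2}$. By Lemma 6(a) there is an $R$ such that $|\widehat{\tilde c}(\tau)|\le\epsilon^{3/2}\sqrt n$ for $|\tau|\ge R/n$ and all large $n$. The range $|\tau|<R/n$ contributes at most $CR\sqrt n$. Thus $\sqrt{n+1}\,c_n\le CR+C\epsilon M_n$ for large $n$. Choosing $C\epsilon\le1/2$ proves (4.3).

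Let $f_1,f_2,f_3$ be bounded functions of a finite-radius graph neighbourhood of a root. Define, with the sum taken modulo translation,
$$\Sigma_n=z_c^n\sum_{(A,x_1,x_2,x_3):\,|A|=n}\ \prod_if_i(A,x_i).$$
We claim that
$$n^{-1/2}\Sigma_n\to\frac{\kappa\mathsf A^3}{\Gamma(3/2)}\prod_i\mu(f_i)=\frac{\mathsf A}{\rho\sqrt\pi}\prod_i\mu(f_i).\tag{4.4}$$

By (4.3), a hub of weight $w$ contributes $O(w\sqrt n)$ to $\Sigma_n$, and only $O(w)$ when an arm is absent. By dominated convergence we may fix the hub $B$ and the three steps. Put $z=z_ce^{-1/n}$ and $n'=n-|B|-3$. Up to a factor asymptotic to $z_c^{|B|+3}\exp(1)\mathsf A^3\sqrt n$, we must integrate $\mathbf 1\{\text{disjoint}\}\prod_i f_i$ against the measure
$$n\,\mathbf 1\{|\omega_1|+|\omega_2|+|\omega_3|=n'\}\,P_z^{\otimes3}.$$

By (4.3), this measure gives mass $O(\sqrt\epsilon)$ to the event that some arm has fewer than $\epsilon n$ edges. If an event $F$ involves only two arms, summing over the third shows that its mass is at most $C\sqrt\epsilon+C\epsilon^{-1/2}P_z^{\otimes 3}(F)$. So locality applies to this measure too. It therefore suffices to integrate products $\prod_iu_i(\omega_i)f_i(\omega_i^*)$ with each $u_i$ local.

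Put $\varphi_i(m)=E_z[u_i(\omega)f_i(\omega^*);|\omega|=m]$. The integral is
$$\frac n{2\pi}\int_{-\pi}^\pi\hat\varphi_1\hat\varphi_2\hat\varphi_3\,e^{-in'\tau}d\tau .$$
By Hausdorff–Young and (4.3), $\int|\hat\varphi_i|^{5/2}\le C\|\varphi_i\|_{5/3}^{5/2}\le C/n$. Together with (3.4) and Lemma 6(a), this shows that the contribution of $|\tau|>R/n$ vanishes as $n\to\infty$ and then $R\to\infty$.

For fixed $y$, (3.4) and the Gamma limit give $\hat\varphi_i(y/n)\to\mu(u_i)\mu(f_i)(1-iy)^{-1/2}$. So the integral tends to $e^{-1}\Gamma(3/2)^{-1}\prod_i\mu(u_i)\mu(f_i)$. This proves (4.4).

With $f_2=f_3=\deg/2$ we have $\Sigma_n=n^2z_c^n\sum_{A\ni0,\,|A|=n}f_1(A,0)$. This proves Theorem 2(b), where $\mathcal P$ is the rooted graph underlying $\mu$. Taking also $f_1=\deg/2$ gives $\Sigma_n=n^3a_nz_c^n$, which proves (c). ∎

## 5. Estimates modulo $r$

From now on we assume (NC) and take $r$ large. We write $\equiv$ for congruence modulo $r$. A *collision* is an unordered pair of distinct congruent vertices, and $W(\omega)$ is the number of collisions of $\omega$.

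We use the standard bound $\langle\cdot\rangle^{a-d}*\langle\cdot\rangle^{b-d}\le C\langle\cdot\rangle^{a+b-d}$, valid on $\mathbb Z^d$ and on $\mathbb T$ when $a,b>0$ and $a+b<d$. For $f\ge0$ and $a>0$, put
$$N_a(f)=V\sup_x\sum_{y\equiv x,\ \|y\|_\infty\ge ar}f(y).$$
If a sum of three vectors has norm at least $3ar$, one of them has norm at least $ar$. Hence
$$N_{3a}(f_1*f_2*f_3)\le\sum_iN_a(f_i)\prod_{i'\ne i}\|f_{i'}\|_1.\tag{5.1}$$

**Lemma 7.** *For $q=(z,\zeta)$ near $q_c$, we have $N_a(G_z)\le C_a\chi(z)$. If $\chi_q\ge r^2$, then*
$$N_a(G_q)\le C_a\chi_q,\qquad N_a(H_q)\le C_a\chi_q\,\chi(z)^{p-1}.$$

*Proof.* The first bound follows from (NC) by comparing the sum with an integral. This settles the case of walks.

For branched models, $K(y)\le C\langle y\rangle^{6-2d}$, so $N_a(K)\le C_a$. Let $z'<z$. Integrating (2.2) in $z$ and using (4.1) gives
$$G_q\le G_{z'}+C\chi(z')^{-1}K*G_q*G_q .$$
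Also $N_a(G_q)\le N_{3a}(G_q)+C_ar^2$, by the bound $G\le C\langle\cdot\rangle^{2-d}$. So (5.1) yields
$$N_a(G_q)\le C_a\Big(r^2+\chi(z')+\frac{\chi_qN_a(G_q)+\chi_q^2}{\chi(z')}\Big).$$
If $\chi(z)>2C_a\chi_q$, choose $z'$ with $\chi(z')=2C_a\chi_q$ and rearrange. Otherwise use $G_q\le G_z$. The bound on $H_q$ follows from (2.1) and (5.1). ∎

For fixed $t>0$ and $z=z_ce^{-t/\sqrt V}$, (4.1) and $d>4p$ give
$$\chi(z)^p\asymp\sqrt V,\qquad\chi(z)/r^2\to\infty .$$
Put $z_-=z_ce^{-1/\sqrt V}$ and $\mathcal E(x)=V^{-\gamma/2}\langle x\rangle^{4-d}$.

**Lemma 8.** *For large $n$ and for $x\in\Lambda$,*
$$\sum_{|\omega|\le n}z_c^{|\omega|}W(\omega)\le Cn^{2+\gamma}/V,\tag{5.2}$$
$$\sum_{X(\omega)=x}z_-^{|\omega|}W(\omega)\le C\mathcal E(x),\qquad\sum_{X(\omega)\equiv x}z_-^{|\omega|}W(\omega)\le C\big(\mathcal E(x)+V^{\gamma/2-1}\big).\tag{5.3}$$

*Proof.* By Lemma 7, chains with $X\in r\mathbb Z^d\setminus\{0\}$ have total weight at most $C\chi(z)/V$. For walks, cutting at the two colliding vertices gives $\sum z^{|\omega|}W\le C\chi(z)^3/V$. For branched models, move the endpoints to the colliding vertices; the original endpoints can be chosen in at most $(n+1)^2$ ways. In both cases $z=z_ce^{-1/n}$ gives (5.2).

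Now take $z=z_-$ and $\chi=\chi(z)$. For every $y\in\mathbb Z^d$,
$$\sum_{X(\omega)=y}z^{|\omega|}W(\omega)\le C(G_z*G_z*\Theta)(y).$$
For walks, $\Theta=G_z\mathbf 1_{r\mathbb Z^d\setminus\{0\}}$. For branched models, apply the path inequality to a subtree spanning the two endpoints and the two colliding vertices. This gives
$$\Theta=\chi U(0)\delta_0+G_zU,\qquad U(y)=\sum_{u\ne0}(G_z*G_z)(y+ru).$$
If $y\equiv v\in\Lambda$, then Lemma 7 and (5.1) give $U(y)\le C\chi^2/V+C\langle v\rangle^{4-d}\mathbf 1\{y\ne v\}$. Using Lemma 7 again, and $\chi\ge r^2$, we find
$$\sum_{y\equiv v}\Theta(y)\le CV^{-\gamma/2}\big(\delta_0(v)+(p-1)r^{-2}\langle v\rangle^{2-d}\big)$$
in all three models. Finally, $G_z*G_z$ is at most $C\langle v\rangle^{4-d}$ at each $y\equiv v$, and its sum over all such $y$ is at most $C(\langle v\rangle^{4-d}+V^{\gamma-1})$. Convolving on the torus proves (5.3). ∎

## 6. Closing a chain around the torus

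Fix $t>0$, and put $z=z_ce^{-t/\sqrt V}$, $\chi=\chi(z)$ and $P=P_z$. For $x\in\Lambda$ define
$$Q_x=V\,\mathbf 1\{X\equiv x,\ X\ne x\}\,P .$$
By Lemma 7 this measure has bounded mass. We show that pinning the endpoint in this way affects only a small final portion of the chain.

Fix $j,\lambda\ge1$, and put $\zeta=1-\lambda/\chi$ and $q=(z,\zeta)$. By (3.6), $\chi_q\sim\chi/(1+\alpha\lambda)$. Constants below do not depend on $j$, $\lambda$ or $x$. We call a quantity *negligible* if its $\limsup$ as $r\to\infty$, taken uniformly in $x$, tends to $0$ as $j,\lambda\to\infty$.

Make three independent geometric cuts with $\Pr(J\ge i)=\zeta^i$, each from the far end of what remains. If all succeed, we get
$$\omega=\omega_0\,e_1\omega_1\,e_2\omega_2\,e_3\omega_3 .$$
Otherwise put $\omega_0=\omega$. Let $\omega^+$ be the set of vertices of $\omega$ outside $\omega_0$. Let $\omega'$ be an independent chain with law $P$, started at $0$; it is needed only for walks.

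**Proposition 9.**

*(a) The law of $(\omega_0,[\omega^*]_j)$ under $Q_x$ is within negligible total variation of the product of the $P$-law of $\omega_0$ and the $\mu$-law of the first $j$ beads.*

*(b) Outside an event of negligible $Q_x\otimes P$-mass, the following hold.*

- *We have $[\omega]_j=[\omega_0]_j$, and the last $j$ beads of $\omega$ lie in $\omega^+$.*
- *The words $[\omega]_j$, $[\omega^*]_j$ and $[\omega']_j$ have diameter less than $r/10$.*
- *The set $\omega^+$ contains no collision.*
- *Any congruence between $\omega^+$ and $\omega_0$ or $\omega'$ is between the last $j$ beads of $\omega$ and $[\omega_0]_j$ or $[\omega']_j$.*

*(c) Outside an event of negligible $P\otimes P$-probability, $[\omega]_j=[\omega_0]_j$, and $\omega^+$ contains no collision and no vertex congruent to a vertex of $\omega_0$ or $\omega'$.*

*Proof.* **Step 1: reduction to independent pieces.** Given $\omega$, some cut fails with probability at most $3\zeta^{\ell/3-1}$. By Lemma 7 applied to $(z,\zeta^{1/3})$, failure has $Q_x$-mass at most $C/\lambda$.

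Under a new measure $\mathbf P$, let $\omega_0,\omega'\sim P$, let $\omega_1,\omega_2,\omega_3\sim P_q$, and let $e_1,e_2,e_3$ be uniform steps, all independent. We call $\omega_1,\omega_2,\omega_3$ the *small* pieces. By (3.5), the law of the pieces on the event of success is
$$c_*\mathbf 1\{\text{the word }\omega\text{ is a chain}\}\,\mathbf P,\qquad c_*=\big(|\mathcal N|z(1-\zeta)\chi_q\big)^3\le C.$$

Call $\omega_i$ *long* if $\|X(\omega_i)\|_\infty\ge r/10$. By Lemma 7, for $0\le i\le3$ and every $y$,
$$\mathbf P\big(X(\omega_i)\equiv y,\ \omega_i\text{ is long}\big)\le C/V.\tag{6.1}$$
A piece fails to be long with probability at most $Cr^2/\chi_q=o(1)$. If $X(\omega)\notin\Lambda$, then some piece is long. Also $V\mathbf P(X(\omega)=x,\ \omega_0\text{ is long})\le Cr^2/\chi=o(1)$. Therefore $V\mathbf 1\{X\equiv x,X\ne x\}\mathbf P$ is within $o(1)$ in total variation of
$$\mathbf Q_x=V\,\mathbf 1\{X(\omega)\equiv x,\text{ and }\omega_0,\dots,\omega_3\text{ are long}\}\,\mathbf P .$$
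If an event $F$ does not involve one of $\omega_0,\dots,\omega_3$, we can integrate out that piece using (6.1). This gives
$$\mathbf Q_x(F)\le C\,\mathbf P(F).\tag{6.2}$$

**Step 2: unwanted congruences.** By (6.2) and tightness, outside $\mathbf Q_x$-mass $o(1)$ every piece has more than $2j$ beads, and the $j$ beads at each of its ends have diameter less than $r/10$.

By (2.2), $\omega_0$ and $\omega'$ have mean size at most $C\sqrt V$, and small pieces have mean size at most $C\sqrt V/\lambda$. There are three kinds of congruence to exclude.

*Within a small piece.* Markov's inequality and (5.2), with $n=\epsilon\sqrt V$, give
$$P_q(W\ge1)\le\frac C{\lambda\epsilon}+C\lambda\epsilon^{2}.$$
Take $\epsilon=\lambda^{-2/3}$. By (6.2) the mass is $O(\lambda^{-1/3})$.

*Between non-adjacent pieces.* These pairs are $(\omega_0,\omega_2)$, $(\omega_1,\omega_3)$, $(\omega',\omega_1)$ and $(\omega',\omega_2)$. Use (6.2) to integrate out $\omega_3,\omega_0,\omega_3,\omega_3$, respectively. The relative position of each pair includes the displacement of an independent long piece, namely $\omega_1,\omega_2,\omega_0,\omega_0$. By (6.1), the expected number of congruences is at most $C/V$ times the product of the mean sizes. This is $O(1/\lambda)$.

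*Between adjacent pieces, away from their junction.* These pairs are the consecutive pieces, together with $(\omega_3,\omega_0)$ and $(\omega_3,\omega')$. For the last two pairs we use that $\omega_3$ ends at $x$ modulo $r$. Read both pieces from the junction. By (6.2), we may treat them as independent chains whose starting points have a fixed offset modulo $r$.

By (2.1) and Lemma 7, the probability that a piece has a vertex congruent to $v\in\Lambda$ outside its first $i$ beads is at most
$$CH^i(v)+CV^{-1/2}.$$
For a small piece the second term improves to $C\lambda^{-1}V^{-1/2}$. Each pair includes a small piece. So the expected number of congruences, other than those between the two groups of $j$ beads at the junction, is at most
$$C\varepsilon_j+CV^{-1/2}\sum_{v\in\Lambda}H(v)+C/\lambda .$$
The middle term is $o(1)$ because $H\in\ell^2$.

Discard all these events, and also the event $X(\omega)=x$. At the three inner junctions, congruent vertices must now be equal, by the diameter bound. The two ends of $\omega$ cannot meet in $\mathbb Z^d$, because $X(\omega)\notin\Lambda$. This proves (b). It also shows that the word is a chain exactly when the following event $I$ occurs: at each inner junction, the $j$ beads on the two sides are disjoint.

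**Step 3: equidistribution.** Fix possible values of the six words $[\omega_i]_j,[\omega_i^*]_j$, $1\le i\le3$. For $y\in\mathbb T$, let $\varphi_i(y)$ be the probability that $\omega_i$ is long, has its two prescribed end words, and has $X(\omega_i)\equiv y$.

By (6.1) and Parseval's identity, $\sum_k|\hat\varphi_i(k)|^2\le C$, where $k$ runs over the dual torus. By (3.4) and Lemma 6(b), $\max_{k\ne0}|\hat\varphi_i(k)|\to0$. Hence, uniformly in $y$,
$$V(\varphi_1*\varphi_2*\varphi_3)(y)=\prod_i\hat\varphi_i(0)+o(1).$$
By (3.4), the product converges to the product of the six $\mu$-probabilities. With no words prescribed, the same argument shows that the total mass tends to $1$.

By Scheffé's lemma, under $\mathbf Q_x$ the six end words and $(\omega_0,e_1,e_2,e_3)$ are therefore asymptotically independent in total variation. The words have their $\mu$-laws, and the remaining variables have their $\mathbf P$-law.

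The event $I$ does not involve $[\omega_3^*]_j$. So by Steps 1 and 2, the $Q_x$-law of $(\omega_0,[\omega^*]_j)$ is within negligible distance of a product measure. Its second factor is the $\mu$-law of $j$ beads, and its first factor does not depend on $x$.

**Step 4: averaging.** We have $V^{-1}\sum_xQ_x=\mathbf 1\{X\notin\Lambda\}P$, and $P(X\in\Lambda)\le Cr^2/\chi\to0$. Averaging over $x$ identifies the first factor with the $P$-law of $\omega_0$, up to a negligible error. This proves (a).

Averaging (b) proves (c). Indeed, under $P$ the end words have tight diameters, while the torus distance from $X$ to $0$ diverges in probability. ∎

## 7. The birthday law

Define measures on $[0,\infty)$ by
$$m_r=V^{-\gamma/2}\sum_{W(\omega)=0}z_c^{|\omega|}\,\delta_{|\omega|/\sqrt V},\qquad m_{r,x}=V^{1-\gamma/2}\sum_{\substack{W(\omega)=0\\X\equiv x,\ X\ne x}}z_c^{|\omega|}\,\delta_{|\omega|/\sqrt V}.$$

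**Proposition 10.** *The measures $m_r$ converge vaguely on $[0,\infty)$ to*
$$m(dy)=\frac{\mathsf A}{\Gamma(\gamma)}\,y^{\gamma-1}e^{-gy^2/2}\,dy,\qquad g=\beta/\rho^2 .$$
*The same holds for $m_{r,x}$ if $x=x_r\in\Lambda$ and $|x|\to\infty$.*

By (4.1), without the constraint $W=0$ the limit is the same measure with $g=0$. Note also that $\beta>0$, since $\mathbb E\,\#(\mathcal P\cap\mathcal P')\le C\|H\|_2^2$.

### 7.1 Trees and animals

For $0<\theta<1$ let $B(\theta)=\mathbb E\,\theta^{\#(\mathcal P\cap\mathcal P')-1}$, so that $\int_0^1B=\beta$. We first show that, for each $t>0$,
$$Q_0[\theta^{W-1}]=B(\theta)\,E_z[\theta^W]+o(1).\tag{7.1}$$

By Proposition 9(b), outside negligible $Q_0$-mass,
$$W(\omega)=W(\omega_0)+\#\big([\omega_0]_j\cap[\omega^*]_j\big),$$
where both words start at $0$. By parts (a) and (c), the left side of (7.1) is within a negligible error of $E_z[\theta^Wf_j]$, where
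$$f_j(\omega)=\int\theta^{\#([\omega]_j\cap[\xi]_j)-1}\,\mu(d\xi).$$

Prepending a fixed bead changes $W$ with probability $O(V^{-1/2})$, by (2.1) and Lemma 7. So Proposition 5 applies to $F=\theta^W$ with $\psi\equiv1$, and gives $E_z[\theta^Wf_j]=\mu(f_j)E_z[\theta^W]+o(1)$. Since $\mu(f_j)\to B(\theta)$, this proves (7.1).

Put $Z_r(h,\theta)=V^{-1/4}\sum_\omega z_c^{|\omega|}h(|\omega|/\sqrt V)\,\theta^{W(\omega)}$. For $h(y)=e^{-ty}$, (7.1) reads
$$V^{3/4}\sum_{X\equiv0,\ X\ne0}z_c^{|\omega|}h(|\omega|/\sqrt V)\,\theta^{W-1}=B(\theta)Z_r(h,\theta)+o(1).\tag{7.2}$$
Any $h\in C_c(0,\infty)$ is within $\epsilon e^{-y}$ of a linear combination of $e^{-y},e^{-2y},\dots$. So (7.2) holds for all such $h$.

A tree or animal $A$ underlies $\|A\|^2$ chains. Exactly $2W(A)$ of them have $X\equiv0$ and $X\ne0$. Hence the left side of (7.2), for the test function $y^2h$, equals
$$2V^{-1/4}\sum_\omega\frac{|\omega|^2}{\|\omega\|^2}\,z_c^{|\omega|}h(|\omega|/\sqrt V)\,W\theta^{W-1}.$$
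For fixed $\theta$, the factor $W\theta^{W-1}$ is bounded. So (4.2) gives
$$\partial_\theta Z_r(h,\theta)=\frac{B(\theta)}{2\rho^2}\,Z_r(y^2h,\theta)+o(1).$$
By (5.2), the error is bounded uniformly in $\theta$ and $r$. We may therefore integrate, to get uniformly in $\theta\in[0,1]$
$$Z_r(h,\theta)=Z_r(h,1)-\int_\theta^1\frac{B(u)}{2\rho^2}\,Z_r(y^2h,u)\,du+o(1).$$
Iterating $N$ times gives
$$Z_r(h,0)=\sum_{i<N}\frac{(-g/2)^i}{i!}\,Z_r(y^{2i}h,1)+O\big(C_h^N/N!\big)+o(1).$$
Let $r\to\infty$ and then $N\to\infty$. We obtain $\int h\,dm_r\to\int h\,dm$. By (4.1), no mass accumulates at $0$. Thus $m_r\to m$.

### 7.2 Self-avoiding walk

Write $\omega\perp\omega'$ if two walks from $0$ meet only at $0$. By (3.1), $\mu^{\otimes2}(\perp)=\alpha$. The two-sided walk $\mathcal P$ has law $\mu^{\otimes2}(\,\cdot\mid\perp)$. This is the normalisation of $\nu$, so it is stationary.

Cut a walk with $W\ge1$ at the two vertices of the first collision to be completed. Place the earlier vertex at $0$, and call the three parts $\omega'^*$, $\omega$ and $\omega''$. Walks with $W=0$ correspond bijectively to self-avoiding walks on the torus. Hence
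$$\chi-\chi^{\mathbb T}(z)=\frac{\chi^3}V\,(P\otimes Q_0\otimes P)(F),\tag{7.3}$$
where $F$ is the event that $\omega'^*\omega\omega''$ is self-avoiding and that $\{0,X(\omega)\}$ is the only collision of $\omega'^*\omega$.

We first localise the constraint on $\omega''$. It starts outside $\Lambda$, so by (2.3) it meets $\omega'$ with mass $o(1)$. Next consider its intersections with $\omega$, other than those between the $j$ vertices on each side of their junction. Cutting $\omega$ at an intersection, and using (5.1), bounds their mass by
$$C\chi^{-1}N_{1/2}\big((GH^j)*G_z\big)\le C\varepsilon_j+CN_{1/6}(G^2)\le C\varepsilon_j+Cr^{4-d}.$$

By Proposition 9(b), up to negligible mass $F$ is therefore the following event: $\omega'^*\omega_0$ is self-avoiding and collision-free, and $[\omega^*]_j\perp[\omega_0]_j,[\omega']_j,[\omega'']_j$. Define
$$f_j(\omega',\omega)=\mu^{\otimes2}\big\{(\xi,\xi'):\ [\xi]_j\perp[\omega]_j,\ [\xi]_j\perp[\omega']_j,\ [\xi]_j\perp[\xi']_j\big\}.$$
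By Proposition 9(a) and (c), the mass in (7.3) is within a negligible error of
$$\chi^{-2}\sum_{\eta:W(\eta)=0}z^{|\eta|}S_{f_j}(\eta).\tag{7.4}$$
Here $S_f(\eta)$ is the sum, over the vertices of $\eta$, of $f$ evaluated on the two halves of $\eta$ issuing from that vertex.

Let $\bar f_j=\mu^{\otimes2}[f_j\mid\perp]$ and $f=f_j-\bar f_j$. We claim that $\sum_\eta z^{|\eta|}S_f(\eta)^2=o(\chi^3)$. Expand the square. The diagonal is $O(\chi^2)$, and each other term splits $\eta$ into three walks. The displacement of the middle walk diverges in probability, so by (2.3) the outer walks meet with probability $o(1)$. By locality and (3.4) the two junctions decouple, and each has mean zero in the limit. This proves the claim.

By Cauchy–Schwarz, we may thus replace $S_{f_j}(\eta)$ in (7.4) by $\bar f_j|\eta|$, with error $o(1)$.

As $j\to\infty$, $\bar f_j/\alpha$ tends to the probability that $0$ is the first point of $\mathcal P\cap\mathcal P'$ along $\mathcal P'$. The two walks are independent and stationary, so re-rooting both at a common point preserves their joint law. Let each common point send mass $1/\#(\mathcal P\cap\mathcal P')$ to the first one. By mass transport, the probability equals $\beta$. Thus $\bar f_j\to\alpha\beta$.

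Put $Y_r(t)=\int e^{-ty}\,m_r(dy)=V^{-1/2}\chi^{\mathbb T}(z)$. Since $\alpha\chi\sim\sqrt V/t$, equation (7.3) becomes
$$\frac{\mathsf A}t-Y_r(t)=-\frac\beta t\,Y_r'(t)+o(1).$$
The transforms $Y_r(t)$ are bounded for every $t>0$. So $(m_r)$ is vaguely precompact, and $Y_r$ and $Y_r'$ converge along every vaguely convergent subsequence. Each limit satisfies
$$\beta Y'=tY-\mathsf A,\qquad0\le Y\le\mathsf A/t .$$
One solution is $\mathsf A\int_0^\infty e^{-ty-\beta y^2/2}dy$. It is the only one, because the homogeneous solution $e^{t^2/(2\beta)}$ is unbounded as $t\to\infty$. Hence $m_r\to m$.

### 7.3 A prescribed endpoint

Let $|x|\to\infty$, in any of the three models. By Proposition 9(a) and (c), the two end words have tight diameters under $Q_x$, up to negligible mass. So they have no congruent vertices. By (b), $W(\omega)=W(\omega_0)$ outside negligible mass. Parts (a) and (c) now give
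$$Q_x(W=0)=P(W=0)+o(1)\qquad\text{for every }t>0 .$$
So $m_{r,x}$ and $m_r$ have the same limiting Laplace transform. This completes the proof of Proposition 10. ∎

## 8. Proof of Theorem 1

Let $z=z_ce^{s/\sqrt V}$ and $M\ge1$. Call a chain *short* if $|\omega|\le M\sqrt V$. The weights of a short chain at $z$, $z_c$ and $z_-$ agree up to a factor $C_M$. Other constants may depend on $s$ but not on $M$.

**Winding cycles.** A cycle on the torus *winds* if its steps have nonzero sum in $\mathbb Z^d$. Projection is a bijection from chains with $W=0$ to torus chains with no winding cycle. Winding cycles occur only for animals.

Any torus chain can be lifted to $\mathbb Z^d$: lift a spanning tree, and attach each remaining edge at the lift of one of its ends. The lift has the same number of edges, and projects back to the original chain.

Suppose that $y$ lies on a winding cycle. Choose the spanning tree to contain all of this cycle except an edge $\{y',y\}$, and attach that edge at $y'$. The lift then has a collision above $y$. The lift and this collision determine the torus chain and $y$.

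A winding cycle has at least $r/L$ vertices. So by (5.3), the short torus chains from $0$ to $x$ that have a winding cycle have total weight at most
$$C_M\,r^{-1}\big(\mathcal E(x)+V^{\gamma/2-1}\big).\tag{8.1}$$
The sum of (8.1) over $x$ is $o(V^{\gamma/2})$.

**Chains that are not short.** Mark a vertex, and use the path inequality (for walks, cut at the marked vertex). At any activity $u$, the torus chains from $0$ to $x$ that are not short have total weight at most
$$\frac{C}{M\sqrt V}\,\chi^{\mathbb T}(u)^{p-1}\,(G_u^{\mathbb T}*G_u^{\mathbb T})(x).\tag{8.2}$$

**Part (a).** By Proposition 10 and (8.1), the contribution of short chains to $V^{-\gamma/2}\chi^{\mathbb T}(z)$ converges to
$$\Phi_M=\int_0^Me^{sy}\,m(dy)\le\Phi(s).$$
Put $Y(u)=V^{-\gamma/2}\chi^{\mathbb T}(u)$. Summing (8.2) over $x$ shows that, for large $r$ and all $u\le z$,
$$Y(u)\le\Phi(s)+1+\frac CM\,Y(u)^{p+1}.$$
Choose $M>C(\Phi(s)+2)^{p+1}$. Then $Y(u)$ never equals $\Phi(s)+2$. Since $Y$ is continuous and $Y(0)\le1$, it follows that $Y(z)<\Phi(s)+2$.

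By (8.2) again, chains that are not short contribute $O(1/M)$ to $Y(z)$. Letting $M\to\infty$ proves the asymptotic formula for $\chi^{\mathbb T}$. It also gives tightness of $|\omega|/\sqrt V$, so the limit law follows from Proposition 10.

**Part (b).** We first need an upper bound inside the window. Put
$$f(x)=\langle x\rangle^{2-d}+V^{\gamma/2-1},\qquad R=\max_x\,G_z^{\mathbb T}(x)/f(x).$$
By lifting and Lemma 7, short chains contribute at most $C_Mf(x)$ to $G_z^{\mathbb T}(x)$. One of $y$ and $x-y$ has torus norm at least $|x|/2$, so
$$(G_z^{\mathbb T}*G_z^{\mathbb T})(x)\le CR\,\chi^{\mathbb T}(z)f(x).$$
By (8.2) and part (a), $R\le C_M+CR/M$. Taking $M$ large shows that $R$ is bounded.

Since $f*f\le C(\langle\cdot\rangle^{4-d}+V^{\gamma-1})$, the quantity (8.2) at $u=z$ is now, for every $M$, at most
$$\frac CM\big(\mathcal E(x)+V^{\gamma/2-1}\big).\tag{8.3}$$

It remains to count the short chains in $\mathbb Z^d$ with $W=0$ and $X\equiv x$. By Proposition 10, those with $X\ne x$ contribute $V^{\gamma/2-1}(\Phi_M+o(1))$.

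For those with $X=x$, (5.3) allows us to drop the constraint $W=0$ at a cost $C_M\mathcal E(x)$. Next,
$$\big|z^n\mathbf 1\{n\le M\sqrt V\}-z_c^n\big|\le C_M(z_c^n-z_-^n).$$
Marking a vertex as in (8.2), and using (4.1), we also have
$$G(x)-G_{z_-}(x)\le C(G*G)(x)\int_{z_-}^{z_c}\chi(u)^{p-1}\,du\le C\mathcal E(x).$$
So these chains contribute $G(x)+O_M(\mathcal E(x))$.

Combining this with (8.1) and (8.3) gives
$$G_z^{\mathbb T}(x)-G(x)=V^{\gamma/2-1}\big(\Phi_M+o(1)+O(1/M)\big)+O_M(\mathcal E(x)).$$
The hypothesis on $x$ says exactly that $\mathcal E(x)=o(V^{\gamma/2-1})$. Let $r\to\infty$ and then $M\to\infty$. ∎
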